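\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\HH}{H}

\title{The level of a field with finitely many square classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
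We prove that if a field has finitely many square classes and \(-1\) is a sum of squares in it, then \(-1\) is a sum of four squares. This answers the Level Question from the algebraic theory of quadratic forms.

The result follows from a local--global principle: in degrees three and above, the mod \(2\) Galois cohomology of such a field, of characteristic not \(2\), is the direct sum of the cohomologies of finitely many henselisations whose residue fields have fewer square classes. To find the valuations, we transfer the dimension drop method of Fisher and Klinge from discrete groups to pro-\(2\) Galois groups.
\end{abstract}

\maketitle

\section{Introduction}

A field \(F\) is \emph{nonreal} if \(-1\) is a sum of squares in \(F\), and the least number of squares needed is the \emph{level} \(s(F)\). Pfister proved that the level is a power of \(2\) and that every power of \(2\) occurs \cite{Pfi65}. His examples are function fields, for which the number of square classes \(q(F) = |F^\times/F^{\times 2}|\) is infinite. Among fields with \(q(F)<\infty\), the levels \(1\), \(2\), and \(4\) are realised by \(\mathbb C\), \(\F_3\), and \(\Q_2\). The \emph{Level Question} asks whether any other level is possible (see \cite{Bec01} and \cite[Chapter XIII]{Lam05}).

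Earlier work on the question has produced lower bounds for \(q(F)\) in terms of \(s(F)\), beginning with Kaplansky \cite{Kap53}. Pfister showed that \(s(F)=2^n\) implies \(q(F)\geqslant 2^{n(n+1)/2}\) \cite{Pfi66}. The strongest bounds known to us are those of Becher, who refined arguments of Pfister, Chang, and Djokovi\'c to prove, in particular, that a nonreal field of level at least \(8\) has at least \(512\) square classes \cite{Bec01}. The Elementary Type Conjecture, which proposes a classification of finitely generated Witt rings \cite{Mar04}, predicts that such a field must have infinitely many.

\subsection{The main results}

We confirm this prediction.

\begin{mainthm}\label{thm:A}
If \(F\) is a nonreal field with finitely many square classes, then \(s(F)\leqslant 4\).
\end{mainthm}

There is also a consequence for formally real fields.

\begin{maincor}\label{cor:B}
In a field with finitely many square classes, every sum of squares is a sum of seven squares. If the field is nonreal, then five squares suffice.
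\end{maincor}

Theorem~\ref{thm:A} comes from a structural result. Write \(\HH^n(F)\) for Galois cohomology with coefficients in \(\F_2\), and \(F_v\) for the henselisation of \(F\) at a Krull valuation \(v\). Call \(v\) \emph{admissible} if its residue characteristic is not \(2\) and its value group is not \(2\)-divisible.

\begin{mainthm}\label{thm:C}
Let \(F\) be a nonreal field of characteristic not \(2\) with \(q(F)<\infty\). There is a finite, possibly empty, set \(S\) of admissible valuations of \(F\) such that
\[
  \HH^n(F)\longrightarrow \bigoplus_{v\in S}\HH^n(F_v)
\]
is an isomorphism for every \(n\geqslant 3\). In particular, if \(F\) has no admissible valuation, then \(\HH^3(F)=0\).
\end{mainthm}

\begin{rem}
The range \(n\geqslant 3\) is optimal, because \(\Q_2\) has no admissible valuation and \(\HH^2(\Q_2)\neq 0\). We do not prove the Elementary Type Conjecture, which would also require an understanding of degree two.
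\end{rem}

\subsection{Dimension drop for Galois groups}

Call a nonzero class \(a\in \HH^1(E)\) \emph{generic} if
\[
  ab=0 \quad\Longrightarrow\quad b\cdot\HH^1(E)\subseteq a\cdot\HH^1(E) \qquad\text{for all } b\in\HH^1(E).
\]
The main new step is that generic classes exist virtually. By a \emph{finite \(2\)-extension} we mean a finite tower of quadratic extensions.

\begin{mainthm}\label{thm:D}
Let \(F\) be a field of characteristic not \(2\) with \(\sqrt{-1}\in F\) and \(1<q(F)<\infty\). Then some finite \(2\)-extension of \(F\) has a generic class.
\end{mainthm}

Our strategy is taken from Fisher and Klinge \cite{FK24}, who build on Kielak \cite{Kie20} and Okun--Schreve \cite{OS24}. They move down a residual chain with poly-\(\Z\), virtually nilpotent quotients until a given \(\ell^2\)-homological computation is visible at a finite stage. On a finite-index subgroup they then choose characters that respect a lexicographic order on the finitely many denominators involved, so that these acquire invertible leading terms. Finally, right exactness of top-degree cohomology converts a vanishing statement into a drop in cohomological dimension.

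We carry out the same three steps for the maximal pro-\(2\) Galois group of a field. The quotients come from radical extensions, and Iwasawa algebras replace Novikov rings. The lexicographic choice is made in Proposition~\ref{prop:tower}. The dimension that drops is the cohomological dimension of \(F\) relative to its henselisations. That the higher \(\ell^2\)-type invariants of a Galois group should vanish was suggested to us by the theorem of Fisher, Linton, and S\'anchez-Peralta on coherent RFRS groups \cite{FLS26}. None of the theorems of these articles is used in the proofs. To pass from a generic class to valuations we use the theory of rigid elements, due to Ware \cite{War81} and Arason--Elman--Jacob \cite{AEJ87}.

\section{Preliminaries}

Theorem~\ref{thm:A} and Corollary~\ref{cor:B} are trivial in characteristic \(2\). From now on, all fields other than residue fields have characteristic different from \(2\). Dimensions are taken over \(\F_2\).

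\subsection{Galois cohomology}\label{subsec:coh}

We identify \(\HH^1(F)\) with \(F^\times/F^{\times 2}\), written additively, and denote the class of \(\xi\in F^\times\) by \([\xi]\). Put \(d(F)=\dim \HH^1(F)\). For \(a\in\HH^1(F)\), put
\[
  \ann(a)=\{b\in\HH^1(F): ab=0\},\qquad n(a)=\dim\ann(a)-1 .
\]
We use the following results.

\begin{enumerate}
\item[(H1)] The ring \(\HH^*(F)\) is the symmetric algebra on \(\HH^1(F)\) modulo the \emph{Steinberg relations} \([\xi][1-\xi]=0\), where \(\xi\neq 0,1\) \cite{Voe03}. These imply \(x^2=[-1]x\) for \(x\in\HH^1(F)\).
\item[(H2)] We have \([\xi][\eta]=0\) if and only if \(\eta=\alpha^2-\xi\beta^2\) for some \(\alpha,\beta\in F\). If \(xy=x'y'\) with \(x,y,x',y'\in\HH^1(F)\), then there is \(w\in\HH^1(F)\) with \(xy=xw=x'w\). The second statement is the Common Slot Theorem \cite[Chapter III]{Lam05}.
\item[(H3)] The annihilator of \(a\in\HH^1(F)\smallsetminus\{0\}\) in \(\HH^*(F)\) is the ideal generated by \(\ann(a)\) \cite[Theorem 3.3]{OVV07}.
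\item[(H4)] We have \([-1]^n=0\) if and only if the sum of \(2^n\) squares is an isotropic form \cite{EL72}. Since levels are powers of \(2\), a nonreal field has level at most \(4\) if and only if \([-1]^3=0\).
\item[(H5)] If \(L\) is the quadratic extension defined by \(a\neq 0\), then restriction and norm give an exact sequence \(0\to\langle a\rangle\to\HH^1(F)\to\HH^1(L)\to\ann(a)\to 0\) \cite[Chapter VII]{Lam05}. Thus \(d(L)=d(F)+n(a)\).
\end{enumerate}

By (H5) and induction, every finite \(2\)-extension \(E/F\) satisfies
\begin{equation}\label{eq:schreier}
  d(E)-1\leqslant [E:F]\,(d(F)-1).
\end{equation}
If \(F\) is nonreal and \(q(F)<\infty\), then (H1) and (H4) show that \(\HH^*(F)\) is generated by finitely many nilpotent elements. Hence \(\HH^n(F)=0\) for large \(n\).

\subsection{Valuations}

A general reference is \cite{EP05}. We write \(\cO_v\), \(\m_v\), \(vF\), and \(\kappa_v\) for the ring, maximal ideal, value group, and residue field of \(v\). A torsion-free Abelian group is \(2\)-divisible if and only if a given subgroup of finite index is. So if \(E/F\) is finite, a valuation of \(E\) is admissible if and only if its restriction to \(F\) is admissible.

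\begin{lem}\label{lem:hensel}
If \(\operatorname{char}\kappa_v\neq 2\), then \(\HH^*(F)\to\HH^*(F_v)\) is surjective, and its kernel is generated by the classes of elements of \(1+\m_v\). Moreover, \(q(F_v)=q(\kappa_v)\cdot|vF/2vF|\).
\end{lem}

\begin{proof}
The extension \(F_v/F\) is immediate and principal units of \(F_v\) are squares, so \(\HH^1(F_v)=F^\times/(1+\m_v)F^{\times 2}\). This gives the formula for \(q(F_v)\). By (H1), it remains to check that each Steinberg relation of \(F_v\) comes from \(F\). If \(\xi\in F_v\) is a principal unit, its relation is trivial. Otherwise, the class of \(1-\xi\) modulo principal units depends only on that of \(\xi\), so \(\xi\) may be replaced by an element of \(F\).
\end{proof}

Call two valuations \emph{\(2\)-independent} if their finest common coarsening has \(2\)-divisible value group.

\begin{lem}\label{lem:approx}
If \(v_1,\dots,v_m\) are admissible and pairwise \(2\)-independent, then \(\HH^n(F)\to\bigoplus_i\HH^n(F_{v_i})\) is surjective for all \(n\geqslant 1\).
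\end{lem}

\begin{proof}
By (H1) we may take \(n=1\). The rings \(\cO_i=\cO_{v_i}\) are pairwise incomparable. Hence the maximal ideals of \(R=\bigcap_i\cO_i\) are the distinct ideals \(\m_i\cap R\), and the localisations at them are the \(\cO_i\) \cite[Section 3.2]{EP05}.

Fix \(i\) and \(\xi\in F^\times\). The rings \(\cO_i\cO_j\) with \(j\neq i\) form a chain and have \(2\)-divisible value groups. Without changing the square class of \(\xi\), we may therefore assume that \(\xi\) is a unit in all of them and, inverting it if necessary, that \(\xi\in\cO_i\).

We claim that \(I=\xi\m_i\cap R\) is not contained in \(\m_j\) for \(j\neq i\). This is clear if \(\xi\in\cO_i^\times\). Otherwise the radical of \(\xi\m_i\) is a prime \(\mathfrak p\) of \(\cO_i\) containing \(\xi\). If \(I\subseteq\m_j\), then \(\mathfrak p\cap R\subseteq \m_j\), so \((\cO_i)_{\mathfrak p}=R_{\mathfrak p\cap R}\) contains \(\cO_i\cO_j\). This is impossible, as \(\xi\) is not a unit of \((\cO_i)_{\mathfrak p}\).

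Thus \(R/I=\cO_i/\xi\m_i\), and the Chinese Remainder Theorem gives an element of \(\xi(1+\m_i)\) that lies in \(1+\m_j\) for all \(j\neq i\). Now apply Lemma~\ref{lem:hensel}.
\end{proof}

Let \(T\leqslant F^\times\) be a subgroup containing \(F^{\times 2}\) and \(-1\). An element \(\xi\in F^\times\smallsetminus T\) is \emph{\(T\)-rigid} if \(1+\xi T\subseteq T\cup\xi T\). Let \(B(T)\) be the complement in \(F^\times\) of the set of \(T\)-rigid elements, so that \(T\subseteq B(T)\).

\begin{thm}[{\cite[Theorem 2.16]{AEJ87}}]\label{thm:AEJ}
Let \(H\leqslant F^\times\) be a subgroup containing \(B(T)\). There is a valuation \(v\) with \(1+\m_v\subseteq T\) and \([\cO_v^\times H:H]\leqslant 2\). If \(B(T)\neq T\), then \(v\) can be chosen with \(\cO_v^\times\subseteq H\).
\end{thm}

\begin{cor}\label{cor:AEJ}
Suppose that \(q(F)<\infty\), that \([F^\times:T]\geqslant 8\), and that \(B(T)\) is a proper subgroup of \(F^\times\). Then there is an admissible valuation \(v\) with \(1+\m_v\subseteq T\).
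\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:AEJ} with \(H=B(T)\). Whether or not \(H=T\), we obtain \(\cO_v^\times H\neq F^\times\), so \(vF\neq 2vF\). We are done unless \(\operatorname{char}\kappa_v=2\), which we now assume.

The group \(\kappa_v^\times/\kappa_v^{\times2}\) is finite and is the projective space of \(\kappa_v\) over the subfield \(\kappa_v^2\). Hence \(\kappa_v\) is perfect. It follows that \(\cO_v^\times\subseteq T\) and \(|vF/2vF|\geqslant 8\). Let \(\Delta\) be the convex subgroup of \(vF\) generated by \(v(2)\). It is enough to show that \(|\Delta/2\Delta|\leqslant 2\), since the coarsening of \(v\) with value group \(vF/\Delta\) then has the required properties.

Let \(\Sigma=\{\delta\in vF\smallsetminus 2vF: 0<\delta<2v(2)\}\). If \(v(\pi)\in\Sigma\), then \(1+\pi\) is not a square: an equation \(\pi=z(z+2)\) forces \(v(\pi)=2v(z)\) or \(v(\pi)\geqslant 2v(2)\). Consequently, elements \(1+\pi\) with distinct values \(v(\pi)\in\Sigma\) have distinct square classes, and \(\Sigma\) is finite.

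Suppose that \(\Delta\neq 2\Delta\). Reducing modulo \(2v(2)\) shows that \(\Sigma\neq\varnothing\); let \(\delta_0\) be its minimum. If \(0<\delta<\delta_0\), then \(\delta\) or \(\delta_0-\delta\) would lie in \(\Sigma\), so \(\delta_0\) is the least positive element of \(vF\). The interval \((0,2v(2))\) is contained in the finite set \(\Sigma\cup(\Sigma+\delta_0)\). Therefore \(\Delta=\Z\delta_0\).
\end{proof}

\subsection{Iwasawa algebras}\label{subsec:iwasawa}

Let \(\Gamma\) be a \(2\)-adic analytic pro-\(2\) group. Its completed group algebra \(\F_2[[\Gamma]]\) is local and Noetherian. If \(\Gamma\) is torsion-free, this ring has finite global dimension \cite{Ser65,Bru66}, so every finitely generated module has a finite resolution by finitely generated free modules.

A finitely generated torsion-free pro-\(2\) group \(\Gamma\) with \([\Gamma,\Gamma]\leqslant\Gamma^4\) is \emph{uniform}. In this case, let \(g_1,\dots,g_d\) be a minimal generating set. Every element of \(\Omega=\F_2[[\Gamma]]\) is then a unique power series in the ordered monomials \((g_1-1)^{\alpha_1}\cdots(g_d-1)^{\alpha_d}\). The graded ring of \(\Omega\) with respect to the augmentation ideal is the polynomial ring on the symbols of the \(g_i-1\) \cite[Chapter 7]{DDMS99}. Thus \(\Omega\) is a Noetherian domain. The \emph{rank} \(\rk M\) of an \(\Omega\)-module is its dimension after extending scalars to the division ring of fractions. Modules are left modules, and a subscript denotes coinvariants.

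\section{Ranks in radical towers}

In this section and the next, \(F\) is as in Theorem~\ref{thm:D}. Let \(F(2)\) be its maximal Galois pro-\(2\) extension and let \(G=\Gal(F(2)/F)\). For an open subgroup \(U\leqslant G\) with fixed field \(E\), the minimal number of generators of \(U\) is \(d(U)=d(E)<\infty\). Let \(K(U)\) be the subgroup fixing all \(2\)-power roots of all elements of \(E\), and put \(\Gamma_U=U/K(U)\). Note that \(K(U)\) lies in the Frattini subgroup of \(U\), and that \(K(U)\leqslant K(U')\) whenever \(U\leqslant U'\).

\begin{lem}\label{lem:kummer}
Let \(U\leqslant G\) be open.
\begin{enumerate}
\item We have \(\Gamma_U\cong\Z_2^{r}\rtimes\overline{\langle\gamma\rangle}\), where \(\overline{\langle\gamma\rangle}\cong\Z_2\) and \(\gamma\) acts by a scalar \(\theta\in 1+4\Z_2\). In particular, \(\Gamma_U\) is uniform.
\item If \(U\) is normal in \(G\), then so is \(K(U)\), and \(G/K(U)\) is torsion-free.
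\end{enumerate}
\end{lem}

\begin{proof}
By Kummer theory, the subgroup of \(\Gamma_U\) fixing the \(2\)-power roots of unity embeds equivariantly in \(\Hom(E^\times,\Z_2(1))\), which is free of finite rank over \(\Z_2\). The quotient is the image of the cyclotomic character. It lies in \(1+4\Z_2\) because \(\sqrt{-1}\in E\), so it is trivial or isomorphic to \(\Z_2\), and the extension splits. This proves (1) when \(U\neq 1\), with \(\theta=1\) in the Abelian case. Applied to \(G\neq 1\), it shows that \(G\) is infinite, so no open subgroup is trivial.

Normality in (2) is clear. Suppose that \(g^2\in K(U)\), and let \(U'=\langle g,U\rangle\), so \([U':U]\leqslant 2\). Since \(\Gamma_{U'}\) is torsion-free, \(g\in K(U')\leqslant U\). Since \(\Gamma_U\) is torsion-free, \(g\in K(U)\).
\end{proof}

The next proposition is our substitute for the compatible multicharacters of \cite{FK24}. The group \(\Gamma_U\) may have very few characters, so we use affine actions on \(\Z_2\) instead. For \(\theta=1\), the argument reduces to the change of variables familiar from Weierstrass preparation.

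\begin{prop}\label{prop:tower}
Let \(\Gamma=\Gamma_U\), let \(\Omega=\F_2[[\Gamma]]\), and let \(M\) be a finitely generated \(\Omega\)-module.
\begin{enumerate}
\item For every open subgroup \(\Gamma'\leqslant\Gamma\), we have \(\dim M_{\Gamma'}\geqslant[\Gamma:\Gamma']\rk M\).
\item There is a chain \(\Gamma=\Gamma_0>\Gamma_1>\cdots\) of open subgroups with \([\Gamma:\Gamma_k]=2^k\) such that \(\dim M_{\Gamma_k}-2^k\rk M\) is bounded.
\end{enumerate}
Consequently, \(\rk M=\inf_{\Gamma'}\dim M_{\Gamma'}/[\Gamma:\Gamma']\).
\end{prop}

\begin{proof}
Choose a free submodule \(M_0\leqslant M\) of rank \(\rk M\). Over the Noetherian domain \(\F_2[[\Gamma']]\), the module \(M_0\) is free of rank \([\Gamma:\Gamma']\rk M\), while \(M\) is generated by \(\dim M_{\Gamma'}\) elements by Nakayama's Lemma. This proves (1).

The torsion module \(M/M_0\) is a quotient of a finite sum \(\bigoplus_j\Omega/\Omega f_j\) with all \(f_j\neq 0\). As coinvariants are right exact, it suffices for (2) to bound the dimension of each \((\Omega/\Omega f_j)_{\Gamma_k}\). This space is isomorphic to the cokernel of \(f_j^*\) acting on \(\F_2[\Gamma/\Gamma_k]\), where \(*\) is the anti-automorphism induced by inversion.

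Let \(\sigma_0=\gamma\), and let \(\sigma_1,\dots,\sigma_r\) be a basis of \(\Z_2^r\). Expand each \(f_j^*\) in the monomials \((\sigma_0-1)^{\alpha_0}\cdots(\sigma_r-1)^{\alpha_r}\). Among the monomials occurring in \(f_j^*\), consider the lexicographically least, where \(\alpha_r\) is compared first. Choose integers \(0=e_0<e_1<\dots<e_r\) successively, so that
\[
  2^{e_i}>\sum_{l<i}\alpha_l2^{e_l}
\]
for the exponent \(\alpha\) of each of these finitely many least monomials. Assign to any monomial the weight \(\sum_i\alpha_i2^{e_i}\). Then \(f_j^*\) has a unique monomial of least weight; call that weight \(w_j\).

Let \(\Gamma\) act on \(\Z_2\), and hence on every \(\Z/2^k\), by
\[
  \gamma(x)=\theta x+1,\qquad \sigma_i(x)=x+2^{e_i}\quad (i\geqslant 1).
\]
These formulas respect the relations \(\gamma\sigma_i\gamma^{-1}=\sigma_i^\theta\). Identify \(\F_2[\Z/2^k]\) with \(\F_2[t]/(t^{2^k})\) by sending \(x\) to \((1+t)^x\). Since \((1+t)^\theta\equiv 1+t \pmod{t^4}\), for all \(m\geqslant 0\) we have
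\[
  (\gamma-1)t^m\equiv t^{m+1}\pmod{t^{m+2}},\qquad (\sigma_i-1)t^m=t^{m+2^{e_i}}\quad(i\geqslant 1).
\]
The first formula shows that \(1\) generates this permutation module. The action on \(\Z/2^k\) is therefore transitive, and the stabilisers \(\Gamma_k\) of \(0\) form a chain with the required indices. Together, the formulas give \(f_j^*t^m\equiv t^{m+w_j}\pmod{t^{m+w_j+1}}\). So the cokernel of \(f_j^*\) has dimension at most \(w_j\) for every \(k\).
\end{proof}

For an open subgroup \(U\leqslant G\), define
\[
  \rho(U)=\inf\left\{\frac{d(W)-1}{[U:W]} \ :\ K(U)\leqslant W\leqslant U,\ W\text{ open}\right\}\geqslant 0 .
\]
Let \(I_U\) be the augmentation ideal of \(\F_2[[U]]\). The proof of integrality below, by a finite free resolution, is standard (compare \cite{FL06}).

\begin{cor}\label{cor:integral}
The \(\F_2[[\Gamma_U]]\)-module \((I_U)_{K(U)}\) has rank \(1+\rho(U)\). If \(U\) is normal in \(G\), then \(\rho(U)/[G:U]\) is an integer.
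\end{cor}

\begin{proof}
For open \(W\leqslant U\), the exact sequence
\[
  0\to\HH_1(W;\F_2)\to(I_U)_W\to\F_2[W\backslash U]\to\F_2\to 0
\]
gives \(\dim(I_U)_W=[U:W]+d(W)-1\). The first claim now follows from Proposition~\ref{prop:tower}. In the same way, \((I_G)_{K(U)}\) has rank \([G:U]+\rho(U)\) over \(\F_2[[\Gamma_U]]\). If \(U\) is normal, then \(G/K(U)\) is torsion-free and \(2\)-adic analytic, so this module has a finite resolution by finitely generated free \(\F_2[[G/K(U)]]\)-modules. The rank of each term over \(\F_2[[\Gamma_U]]\) is divisible by \([G:U]\), and rank is additive.
\end{proof}

\section{Generic square classes}

We now compare \(\rho(U)\) with the cup product.

\begin{lem}\label{lem:fox}
Let \(U\leqslant G\) be open with fixed field \(E\), and let \(a\in\HH^1(E)\) be nonzero. Then \(n(a)\geqslant\rho(U)\). If equality holds, then \(a\) is generic.
\end{lem}

\begin{proof}
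Take a minimal pro-\(2\) presentation of \(U\), with generators \(g_1,\dots,g_d\) and relators \(r_l\). Let \(\chi_1,\dots,\chi_d\) be the dual basis of \(\HH^1(U;\F_2)=\HH^1(E)\). Inflation embeds \(\HH^2(U;\F_2)\) in \(\HH^2(E)\). The relators form a basis of the dual of \(\HH^2(U;\F_2)\), and the coefficient of \((g_i-1)(g_j-1)\) in the Magnus expansion of \(r_l\) is \(\langle\chi_i\chi_j,r_l\rangle\) \cite[Section III.9]{NSW08}.

Over \(\Omega=\F_2[[\Gamma_U]]\), the module \((I_U)_{K(U)}\) is the quotient of \(\Omega^d\) by the rows of the Fox matrix \((\partial r_l/\partial g_j)\). The entries of this matrix lie in the augmentation ideal. Their degree one parts in the graded ring \(\F_2[t_1,\dots,t_d]\) form the matrix
\[
  J(t)=\Big(\sum_i\langle\chi_i\chi_j,r_l\rangle t_i\Big)_{l,j},
\]
which represents multiplication by \(\sum_i t_i\chi_i\) on \(\HH^1(E)\). Let \(m\) be the rank of \(J(t)\) over \(\F_2(t_1,\dots,t_d)\). If some rows of \(J(t)\) are independent, then the corresponding rows of the Fox matrix are independent over \(\Omega\), as one sees by taking the lowest-order terms of a relation. Hence \(1+\rho(U)\leqslant d-m\) by Corollary~\ref{cor:integral}. Specialising \(J(t)\) at \(a\) gives
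\[
  d-1-n(a)=\dim a\HH^1(E)\leqslant m\leqslant d-1-\rho(U),
\]
so \(n(a)\geqslant\rho(U)\).

If equality holds, then \(a\HH^1(E)\) has a basis \(ay_1,\dots,ay_m\). Suppose that \(ab=0\) and \(bc\notin a\HH^1(E)\) for some \(b,c\in\HH^1(E)\). For an indeterminate \(\varepsilon\), multiplication by \(a+\varepsilon c\) sends \(y_1,\dots,y_m,\varepsilon^{-1}b\) to
\[
  ay_1+\varepsilon cy_1,\ \dots,\ ay_m+\varepsilon cy_m,\ bc .
\]
These vectors are independent over \(\F_2(\varepsilon)\), since they are independent at \(\varepsilon=0\). Thus a specialisation of \(J(t)\) has rank greater than \(m\), which is impossible.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:D})]
By Corollary~\ref{cor:integral}, we can choose an open normal subgroup \(U\) for which the non-negative integer \(\beta=\rho(U)/[G:U]\) is as small as possible. If \(W\) is any open subgroup and \(U'\leqslant W\) is open and normal in \(G\), then \eqref{eq:schreier} gives
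\[
  \frac{d(W)-1}{[G:W]}\geqslant\frac{d(U')-1}{[G:U']}\geqslant\frac{\rho(U')}{[G:U']}\geqslant\beta .
\]
It follows that \(\rho(W)\geqslant\beta[G:W]\) for every open subgroup \(W\).

Apply Proposition~\ref{prop:tower}(2) to \((I_U)_{K(U)}\), and let \(W_k\leqslant U\) be the preimage of \(\Gamma_k\). Since \(\dim(I_U)_{W_k}=2^k+d(W_k)-1\), the integers
\[
  c_k=d(W_k)-\beta[G:W_k]
\]
are bounded. Let \(a_k\in\HH^1(W_k;\F_2)\) be the class with kernel \(W_{k+1}\). By (H5) and Lemma~\ref{lem:fox},
\[
  c_{k+1}-c_k=n(a_k)-\beta[G:W_k]\geqslant n(a_k)-\rho(W_k)\geqslant 0 .
\]
Therefore \(n(a_k)=\rho(W_k)\) for large \(k\). By Lemma~\ref{lem:fox}, \(a_k\) is then a generic class of the fixed field of \(W_k\).
\end{proof}

\section{From generic classes to valuations}

The aim of this section is the following.

\begin{prop}\label{prop:valuations}
Let \(E\) be a field with \(\sqrt{-1}\in E\) and \(q(E)<\infty\), and suppose that \(E\) has a generic class \(a\). Then there are finitely many admissible valuations \(w_i\) of \(E\) such that \(\HH^n(E)\to\bigoplus_i\HH^n(E_{w_i})\) is injective for all \(n\geqslant 3\).
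\end{prop}

Throughout the section, write \(A=\bigoplus_n A_n\) for \(\HH^*(E)\). A product of subspaces means the span of the products of their elements. Every element of \(A_1\) has square zero. By (H3) and genericity,
\begin{equation}\label{eq:exact}
  a\alpha=0\iff\alpha\in aA_{n-1}\qquad\text{for }\alpha\in A_n,\ n\geqslant 2 .
\end{equation}

\subsection{Blocks}

Let
\[
  Z=\{z\in A_1: azA_1=0\}=\{z\in A_1: zA_1\subseteq aA_1\},\qquad V=A_1/Z .
\]
Note that \(a\in\ann(a)\subseteq Z\). The map \((x,y)\mapsto axy\) is a non-degenerate alternating pairing \(V\times V\to aA_2\). Let \(\mathcal C\) be its \emph{centroid}: the algebra of endomorphisms \(\varphi\) of \(V\) for which there is an endomorphism \(\psi\) of \(aA_2\) satisfying
\[
  a\varphi(x)y=\psi(axy)\qquad\text{for all }x,y\in V .
\]
Every element of \(\mathcal C\) is self-adjoint for the pairing. Applying this to \(\varphi\), \(\varphi'\), and \(\varphi\varphi'\) shows that \(\mathcal C\) is commutative. Let \(e_1,\dots,e_m\) be its primitive idempotents, with \(m=0\) if \(V=0\). Put \(V_i=e_iV\) and \(P_i=aV_iV_i\). The \(V_i\) are mutually orthogonal, so each is non-degenerate and has dimension at least \(2\). The endomorphism \(\psi\) attached to \(e_i\) is the identity on \(P_i\) and zero on the other \(P_j\). Hence
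\begin{equation}\label{eq:blocks}
  V=\bigoplus_i V_i,\qquad aA_2=\bigoplus_i P_i .
\end{equation}
Let \(X_i\) and \(Y_i\) be the preimages in \(A_1\) of \(V_i\) and \(\bigoplus_{j\neq i}V_j\), respectively.

\begin{lem}\label{lem:detect}
If \(n\geqslant 2\) and \(\alpha\in A_n\) lies in the ideal \((Y_i)\) for every \(i\), then \(\alpha\in aA_{n-1}\).
\end{lem}

\begin{proof}
Since \(ZA_1=aA_1\), the algebras \(A/(a)\) and \(A/(Z)\) agree in degrees at least \(2\). By (H1), \(A/(Z)\) is a quadratic algebra generated by \(V\). By \eqref{eq:exact}, multiplication by \(a\) identifies its degree two part with \(aA_2\). So \eqref{eq:blocks} shows that its defining relations are \(V_iV_j=0\) for \(i\neq j\), together with relations within the individual \(V_i\). In positive degrees, \(A/(Z)\) is therefore the direct sum of the algebras \(A/(Y_i)\).
\end{proof}

\subsection{The valuation attached to a block}

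Fix \(i\), and abbreviate \(e=e_i\), \(X=X_i\), \(Y=Y_i\), \(P=P_i\), and \(P'=\bigoplus_{j\neq i}P_j\). Then
\begin{equation}\label{eq:rules}
  aXA_1=P,\qquad aYA_1=P',\qquad P\cap P'=0,\qquad XY\subseteq aA_1,
\end{equation}
where the last inclusion follows from \(aXY=0\) and \eqref{eq:exact}. Also, an element \(u\in A_1\) lies in \(Y\) if and only if \(auX=0\).

\begin{lem}\label{lem:T}
There is a subspace \(T\) with \(Y=T\oplus\langle a\rangle\) and \(TX\subseteq aY\).
\end{lem}

\begin{proof}
For \(y\in Y\) and \(x\in X\), write \(yx=au\). The element \(u\) is unique modulo \(\ann(a)\subseteq Z\), so its component \(\varphi_y(x)\) in \(V_i\) is well defined and is bilinear in \(y\) and \(x\). For \(x'\in X\) we have
\begin{equation}\label{eq:phi}
  yxx'=a\varphi_y(x)x'\in P .
\end{equation}
If \(\alpha\in XX\) and \(a\alpha=0\), then \(\alpha\in aA_1\), so \(y\alpha\in P\cap P'=0\). Thus \(a\alpha\mapsto y\alpha\) defines an endomorphism \(\psi\) of \(P\), and \(a\varphi_y(x)x'=\psi(axx')\). It follows that \(\varphi_y\) vanishes on \(Z\), and that its extension by zero on the other blocks belongs to \(e\mathcal C\).

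We claim that \(\varphi_y\) is idempotent. Given \(x\in X\), apply the Common Slot Theorem to \(yx=au\) to obtain \(w\in A_1\) with \(yx=yw=aw\). Write \(w=w'+w''\) with \(w'\in X\) and \(w''\in Y\), so that \(w'\) represents \(\varphi_y(x)\). For \(x'\in X\), equation \eqref{eq:phi} gives
\[
  aw'x'=awx'=ywx'=a\varphi_y(w')x'+y(w''x') .
\]
The last term lies in \(P'\) by \eqref{eq:rules}. Comparing components in \(P\) yields \(\varphi_y(w')=w'\) in \(V_i\), which proves the claim.

Since \(e\) is primitive, \(\varphi_y=\tau(y)e\) for a linear form \(\tau\colon Y\to\F_2\). Clearly \(\tau(a)=1\). Take \(T=\ker\tau\).
\end{proof}

Let \(\bar A=A/(T)\). We use a bar for images in \(\bar A\), including the images of elements of \(E^\times\). The space \(X\) surjects onto \(\bar A_1\), and \(\dim\bar A_1=1+\dim V_i\geqslant 3\). Call a nonzero \(x\in\bar A_1\) \emph{rigid} if its annihilator in \(\bar A_1\) is \(\{0,x\}\). Let \(N\subseteq\bar A_1\) be the set of elements that are not rigid, including \(0\). Part (3) of the next lemma adapts an argument of Berman, Cordes, and Ware \cite{BCW80}.

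\begin{lem}\label{lem:rigid}
The following hold.
\begin{enumerate}
\item The class \(\bar a\) is rigid.
\item Every nonzero element of \(N\) has the form \(\bar\xi\) for some \(\xi\in E^\times\) with \(\overline{1+\xi}\notin\{0,\bar\xi\}\).
\item The set \(N\) is a subspace.
\item The annihilator of \(\bar a\) in \(\bar A\) is \(\bar a\bar A\).
\end{enumerate}
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:lift}
  XX\cap TA_1\subseteq aY .
\end{equation}
If \(\alpha\) lies in the intersection, then \(a\alpha\in P\cap P'=0\), so \(\alpha=au\) for some \(u\in A_1\). By Lemma~\ref{lem:T}, \(auX\subseteq TXA_1\subseteq P'\). Since also \(auX\subseteq P\), we get \(auX=0\), and so \(u\in Y\).

(1) If \(x\in X\) and \(\bar a\bar x=0\), then \(ax\in aY\) by \eqref{eq:lift}. Hence \(x\in Y\), and \(\bar x\in\{0,\bar a\}\).

(2) Let \(x,u\in X\) satisfy \(\bar x\neq 0\), \(\bar x\bar u=0\), and \(\bar u\notin\{0,\bar x\}\). By (1), \(\bar x\neq\bar a\) and so \(\bar x\bar a\neq0\). By \eqref{eq:lift} and the Common Slot Theorem, \(xu=xw=aw\) for some \(w\), which necessarily lies in \(Y\). Then \(\bar w\in\{0,\bar a\}\) and \(\bar x\bar w=0\), so \(\bar w=0\). Replacing \(u\) by \(u+w\), we may assume that \(xu=0\) in \(A\). Write \(x=[\xi_0]\). By (H2), \(u=[\alpha^2-\xi_0\beta^2]\) for some \(\alpha,\beta\in E\), and both are nonzero because \(\bar u\notin\{0,\bar x\}\). Take \(\xi=-\xi_0\beta^2/\alpha^2\).

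(3) Suppose that \(x,y\in N\) and that \(z=x+y\) is rigid. Then \(x\) and \(y\) are distinct and nonzero. Choose \(\xi,\eta\) for \(x,y\) as in (2), and set \(u=\overline{1+\xi}\) and \(w=\overline{1+\eta}\). Since \(-1\) is a square, the Steinberg relations give \(ux=wy=0\). The elements \(\lambda=1+\xi\eta\) and \(\mu=\xi+\eta\) are nonzero, and rigidity of \(z\) gives \(\bar\lambda\in\{0,z\}\) and \(\bar\mu\in\{x,y\}\). Since \(\lambda+\mu=(1+\xi)(1+\eta)\), the Steinberg relation for \(-\mu/\lambda\) reads
\[
  (u+w+\bar\lambda)(\bar\lambda+\bar\mu)=0 .
\]
Here \(\bar\lambda+\bar\mu\in\{x,y\}\), and by symmetry we may suppose that it equals \(x\). Writing \(\bar\lambda=\delta z\) with \(\delta\in\F_2\), we obtain \(wz=wx=\delta xz\). Rigidity of \(z\) now gives \(w\in\langle x,y\rangle\). But \(wy=0\) and \(xy=xz\neq 0\), so \(w\in\{0,y\}\). This contradicts the choice of \(\eta\).

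(4) By (1) and (3), there is a linear form \(\ell\) on \(\bar A_1\) with \(\ell(N)=0\) and \(\ell(\bar a)=1\). Extend it to a derivation \(\partial\) of the symmetric algebra on \(\bar A_1\). By (H1), the defining relations of \(\bar A\) are products \(xy\) of elements of degree one. For such a relation, \(\partial(xy)=\ell(x)y+\ell(y)x\) vanishes. Indeed, this is clear if \(\ell(x)=\ell(y)=0\), and if \(\ell(x)=1\), say, then \(x\) is rigid and \(y\in\{0,x\}\). So \(\partial\) descends to \(\bar A\). If \(\bar a\alpha=0\), then applying \(\partial\) gives \(\alpha=\bar a\,\partial\alpha\).
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{prop:valuations})]
For each block, let \(T_i\) be the subspace given by Lemma~\ref{lem:T}, and let \(\widetilde T_i\) be its preimage in \(E^\times\). This subgroup has index at least \(8\). By the Steinberg relations and Lemma~\ref{lem:rigid}(2), an element of \(E^\times\) is \(\widetilde T_i\)-rigid exactly when its image in \(A/(T_i)\) is rigid. Hence \(B(\widetilde T_i)\) is a proper subgroup of \(E^\times\), by Lemma~\ref{lem:rigid}(1) and (3). Corollary~\ref{cor:AEJ} provides an admissible valuation \(w_i\) with \(1+\m_{w_i}\subseteq\widetilde T_i\).

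Let \(n\geqslant 3\), and suppose that \(\alpha\in A_n\) vanishes over every \(E_{w_i}\). By Lemma~\ref{lem:hensel}, \(\alpha\in(T_i)\subseteq(Y_i)\) for all \(i\). By Lemma~\ref{lem:detect}, \(\alpha=a\alpha'\) with \(\alpha'\in A_{n-1}\). By Lemma~\ref{lem:rigid}(4), \(\alpha'\in(T_i,a)=(Y_i)\) for all \(i\). Since \(n-1\geqslant 2\), Lemma~\ref{lem:detect} applies again and gives \(\alpha'\in aA_{n-2}\). Thus \(\alpha=0\).
\end{proof}

\section{Cohomological dimension relative to valuations}

It remains to descend from a finite \(2\)-extension to the original field. Let \(S\) be a finite set of valuations of \(F\), and let \(M\) be a discrete module over the absolute Galois group \(G_F\). Define \(\HH^n(F,S;M)\) using the mapping cone of the restriction map on continuous cochains. These groups fit into an exact sequence
\[
  \cdots\to\bigoplus_{v\in S}\HH^{n-1}(F_v;M)\to\HH^n(F,S;M)\to\HH^n(F;M)\to\bigoplus_{v\in S}\HH^n(F_v;M)\to\cdots,
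\]
and a short exact sequence of modules induces a long exact sequence of relative groups. For a finite separable extension \(E/F\), let \(S_E\) be the set of all extensions to \(E\) of members of \(S\). The next lemma uses right exactness in the top degree, as in \cite{FK24}.

\begin{lem}\label{lem:descent}
Let \(F\) be nonreal with \(q(F)<\infty\), let \(S\) be a finite set of admissible valuations, and let \(E/F\) be a finite \(2\)-extension. If \(\HH^n(E,S_E;\F_2)=0\) for all \(n\geqslant 3\), then \(\HH^n(F,S;\F_2)=0\) for all \(n\geqslant 3\).
\end{lem}

\begin{proof}
The fields \(F\) and \(F_v\) are nonreal with finitely many square classes, so \(\HH^n(F,S;\F_2)=0\) for large \(n\) by Section~\ref{subsec:coh}. Suppose that the largest \(n\) with \(\HH^n(F,S;\F_2)\neq0\) exists and is at least \(3\).

Let \(M=\F_2[G_F/G_E]\), and let \(M'\) be the kernel of the augmentation \(M\to\F_2\). The group \(G_F\) acts on \(M\) through a finite \(2\)-group, so every composition factor of \(M'\) is trivial. Hence \(\HH^{n+1}(F,S;M')=0\), and \(\HH^n(F,S;M)\) surjects onto \(\HH^n(F,S;\F_2)\). By Shapiro's Lemma and the double coset formula, \(\HH^n(F,S;M)\cong\HH^n(E,S_E;\F_2)=0\). This is a contradiction.
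\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:C})]
If \(F(\sqrt{-1})\) is quadratically closed, let \(E=F(\sqrt{-1})\). Otherwise, let \(E\) be a finite \(2\)-extension of \(F(\sqrt{-1})\) with a generic class, as given by Theorem~\ref{thm:D}. In both cases there is a finite set \(S\) of admissible valuations of \(F\) such that
\begin{equation}\label{eq:res}
  \HH^n(E)\longrightarrow\bigoplus_{w\in S_E}\HH^n(E_w)
\end{equation}
is injective for all \(n\geqslant 3\). In the first case we take \(S=\varnothing\), and in the second we take the restrictions of the valuations of Proposition~\ref{prop:valuations}. Choose such a set \(S\) with \(|S_E|\) minimal.

We claim that the members of \(S_E\) are pairwise \(2\)-independent. If not, two distinct members \(w,w'\) have an admissible common coarsening \(w''\). Let \(v,v',v''\) be the restrictions to \(F\), where possibly \(v=v'\), and put \(S'=(S\smallsetminus\{v,v'\})\cup\{v''\}\). Every extension of \(v\) or \(v'\) to \(E\) coarsens to a unique extension of \(v''\), and every extension of \(v''\) arises in this way. We obtain a surjection \(S_E\to S'_E\) that identifies \(w\) and \(w'\). The henselisation at a coarsening embeds in the henselisation at the original valuation, so \eqref{eq:res} remains injective for \(S'\). This contradicts minimality.

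By Lemma~\ref{lem:approx}, the map \eqref{eq:res} is therefore surjective for \(n\geqslant 1\). Hence \(\HH^n(E,S_E;\F_2)=0\) for \(n\geqslant 3\). By Lemma~\ref{lem:descent}, \(\HH^n(F,S;\F_2)=0\) for \(n\geqslant 3\), and the theorem follows from the long exact sequence.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:A})]
Suppose that \(F\) is a counterexample with \(q(F)\) minimal. By (H4), \([-1]^3\neq 0\) in \(\HH^3(F)\). By Theorem~\ref{thm:C}, there is an admissible valuation \(v\) with \([-1]^3\neq 0\) in \(\HH^3(F_v)\), so \(s(F_v)>4\).

The residue field \(\kappa_v\) is nonreal: take a nontrivial vanishing sum of squares in \(F\), divide it by a term of least value, and reduce. By Hensel's Lemma, \(s(\kappa_v)\geqslant s(F_v)>4\). On the other hand, Lemma~\ref{lem:hensel} gives
\[
  q(\kappa_v)=\frac{q(F_v)}{|vF/2vF|}\leqslant\frac{q(F)}{2}.
\]
This contradicts the minimality of \(q(F)\).
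\end{proof}

The deduction of Corollary~\ref{cor:B} is a classical computation, which we include for completeness.

\begin{proof}[Proof (of Corollary~\ref{cor:B})]
If \(F\) is nonreal, use Theorem~\ref{thm:A} and the identity \(x=(\frac{x+1}{2})^2-(\frac{x-1}{2})^2\). Now let \(F\) be formally real and let \(x\neq 0\) be a sum of squares. The field \(F(\sqrt{-x})\) is nonreal and has finitely many square classes, so
\[
  -1=\sum_{i=1}^4(\alpha_i+\beta_i\sqrt{-x})^2
\]
for some \(\alpha_i,\beta_i\in F\). Put \(b=\sum_i\beta_i^2\). Then \(\sum_i\alpha_i\beta_i=0\) and \(xb=1+\sum_i\alpha_i^2\neq 0\). By Euler's four-square identity, \(b\sum_i\alpha_i^2\) is the sum of \((\sum_i\alpha_i\beta_i)^2=0\) and three further squares. Hence \(xb^2=b+b\sum_i\alpha_i^2\) is a sum of seven squares.
\end{proof}

\section{Questions}

Our proof of Theorem~\ref{thm:D} gives no bound on the degree of the extension. This does no harm in degrees three and above, thanks to Lemma~\ref{lem:descent}, but it loses information in degree two.

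\begin{q}
Does every field as in Theorem~\ref{thm:D} have a generic class itself?
\end{q}

By \eqref{eq:exact}, a positive answer would show that when \(\HH^3(F)=0\), a single quadratic extension of such a field splits all of \(\HH^2(F)\).

The bound of five squares in Corollary~\ref{cor:B} is attained by \(\Q_2((t))\). We do not know the optimal bound for formally real fields.

\begin{q}
In a formally real field with finitely many square classes, is every sum of squares a sum of five squares?
\end{q}

\end{document}
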